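\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Open Problem}
\newtheorem*{cn}{Combinatorial Nullstellensatz}
\newtheorem*{hall}{Hall's Theorem}
\newtheorem*{chern}{Chernoff's Bound}
\newtheorem*{bries}{Brieskorn's Theorem}
\newtheorem*{del}{Deligne's Theorem}
\newtheorem*{hyp}{Hypercohomology}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathrm{E}}

\begin{document}

\title[]{Sharp bounds for weak and strong weightings of all uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assign weights to the edges of a hypergraph and color each vertex by the total weight of the edges containing it. Bennett, Dudek, Frieze and Helenius proved that, in almost all $r$-uniform hypergraphs, the weights $1$ and $2$ suffice to make every edge rainbow, and they made two conjectures about arbitrary $r$-uniform hypergraphs. We prove both. If no two vertices lie in exactly the same edges, then the weights $1,\dots,r^2-r+1$ suffice to make every edge rainbow. This is optimal when $r-1$ is a prime power, and asymptotically optimal as $r\to\infty$. If there is no isolated edge, then the weights $1,2,3$ suffice to leave no edge monochromatic, which is optimal for every $r$. The first result holds for arbitrary lists of weights, so for $r=2$ it proves the list 1-2-3 conjecture. We also show that two weights suffice in random hypergraphs with edge probability as small as $(1+\varepsilon)r!/n^{r-2}$. The main tool is a sharp Hall-type condition for a product of linear forms to contain a monomial with small exponents.
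\end{abstract}

\maketitle

\section{Introduction}

Let $H=(V,E)$ be a finite hypergraph without repeated edges. A \emph{weight function} $\omega:E\to\mathbb{R}$ induces the vertex-coloring $c(v)=\sum_{e\ni v}\omega(e)$. This coloring is \emph{strong} if no two vertices of an edge share a color, and \emph{weak} if every edge receives at least two colors. We call $H$ \emph{strongly} (or \emph{weakly}) \emph{$w$-weighted} if some $\omega:E\to\{1,\dots,w\}$ induces a strong (or weak) coloring. We call $H$ \emph{strongly $w$-choosable} if, whenever each edge is given a list of $w$ real numbers, weights inducing a strong coloring can be chosen from the lists.

An edge \emph{separates} two vertices if it contains exactly one of them, and it \emph{splits} a set of vertices if it separates two of its members. A hypergraph is \emph{nice} if any two vertices are separated by some edge.

Karo\'nski, \L{}uczak and Thomason~\cite{KLT} conjectured that the weights $1,2,3$ suffice for all graphs with no isolated edge. This 1-2-3 Conjecture was proved by Keusch~\cite{Keusch}. Bartnicki, Grytczuk and Niwczyk~\cite{BGN} conjectured that arbitrary lists of size~$3$ suffice, and Wong and Zhu~\cite{WZ} conjectured that this remains true if a prescribed number is added to the color of each vertex. Cao~\cite{Cao} proved these statements for lists of size~$17$, and Zhu~\cite{Zhu} for lists of size~$5$. (See~\cite{Deng} for recent progress on regular graphs.)

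For hypergraphs, Kalkowski, Karo\'nski and Pfender~\cite{KKP} showed that if all edges have size at most $r$ and every edge is split by another, then $H$ is weakly $\max\{5,r+1\}$-weighted. They asked whether a bound independent of $r$ holds in the uniform case. Bennett, Dudek, Frieze and Helenius~\cite{BDFH} proved that for each $r\ge3$ almost all $r$-uniform hypergraphs are strongly $2$-weighted, extending a theorem of Addario-Berry, Dalal and Reed~\cite{ADR} on graphs, and they determined how often a single weight is enough. They conjectured that for every $r\ge 3$ there is a constant $w$ such that \emph{all} nice $r$-uniform hypergraphs are strongly $w$-weighted, and that \emph{all} $r$-uniform hypergraphs without isolated edges are weakly $3$-weighted. As far as we know, no finite bound was available in the first conjecture for any $r\ge 3$, and $\max\{5,r+1\}$ was the best bound in the second. In this paper we prove both conjectures.

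We begin with the lower bounds that our results will match.

\begin{theorem}\label{thm:lb}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \textup{(\cite{BDFH})} Some nice $r$-uniform hypergraph fails to be strongly $(r^2-r)$-weighted whenever $r-1$ is a prime power. For general $r$ the same holds with $r^2-o(r^2)$ in place of $r^2-r$.
\item Let $2\le\ell\le r$, where $\ell$ divides $2r$. Then, there is a hypergraph with edges of sizes $\ell$ and $r$, each split by another edge, which is not weakly $(2r/\ell)$-weighted.
\end{enumerate}
\end{theorem}

Part~(ii) interpolates between examples from~\cite{KKP} ($\ell=2$) and~\cite{BDFH} ($\ell=r$). Our main result is the following.

\begin{theorem}\label{thm:strong}
Let $r\ge2$. Then, every nice hypergraph with edges of size at most $r$ is strongly $(r^2-r+1)$-choosable. In particular, every nice $r$-uniform hypergraph is strongly $(r^2-r+1)$-weighted.
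\end{theorem}

Let $w(r)$ be the least $w$ for which all nice $r$-uniform hypergraphs are strongly $w$-weighted. Theorems~\ref{thm:lb} and~\ref{thm:strong} give $w(r)=r^2-r+1$ whenever $r-1$ is a prime power, so that $w(3)=7$, $w(4)=13$, $w(5)=21$ and $w(6)=31$. In general they give $w(r)=(1-o(1))r^2$. The proof allows a prescribed number to be added to each color. Hence the case $r=2$ settles the conjectures of~\cite{BGN} and~\cite{WZ} stated above, and reproves Keusch's theorem.

For weak colorings we obtain the optimal bound in every uniformity.

\begin{theorem}\label{thm:weak}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $r\ge2$. Then, every $r$-uniform hypergraph without isolated edges is weakly $3$-weighted.
\item More generally, let $2\le\ell\le r$. If all edges of $H$ have size between $\ell$ and $r$, and every edge is split by another, then $H$ is weakly $(\lceil 2r/\ell\rceil+1)$-weighted.
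\end{enumerate}
In both parts the weights may be taken from arbitrary lists of positive numbers of the stated size.
\end{theorem}

We also give a deterministic condition under which two weights are enough. Let $H^{(r)}(n,p)$ be the random hypergraph in which each $r$-subset of $[n]$ is an edge independently with probability $p$.

\begin{theorem}\label{thm:two}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $H$ be an $r$-uniform hypergraph on $n>r$ vertices in which any two vertices are separated by at least $2r(n-r)$ edges. Then, $H$ is strongly $2$-choosable. In fact, all $n$ colors can be made distinct.
\item Fix $r\ge3$ and $\varepsilon>0$, and let $p\ge(1+\varepsilon)r!/n^{r-2}$. Then, $H^{(r)}(n,p)$ satisfies the hypothesis of~(i) with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

The case $p=1/2$ contains the statement from~\cite{BDFH} that almost all $r$-uniform hypergraphs are strongly $2$-weighted.

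As in~\cite{BGN}, we use the Combinatorial Nullstellensatz, so we need a suitable monomial in a product of linear forms. Given linear forms $L_1,\dots,L_m$ in $x_1,\dots,x_n$ and $I\subseteq[m]$, let $N(I)$ be the set of all $j$ such that $x_j$ has a nonzero coefficient in some $L_i$ with $i\in I$. A polynomial \emph{contains} a monomial if the corresponding coefficient is nonzero.

\begin{theorem}\label{thm:forms}
Let $L_1,\dots,L_m\in\C[x_1,\dots,x_n]$ be linear forms and let $k_1,\dots,k_n$ be nonnegative integers such that
\begin{equation}\label{eq:hall}
\sum_{j\in N(I)}k_j\ge 2|I|-1\qquad\text{for every nonempty } I\subseteq[m].
\end{equation}
Then, $L_1\cdots L_m$ contains a monomial dividing $x_1^{k_1}\cdots x_n^{k_n}$.
\end{theorem}

The proof uses the cohomology of the complement of a hyperplane arrangement. It adapts a method of Esnault, Schechtman and Viehweg~\cite{ESV} to integer exponents. The closest earlier result we know is due to Kirkup~\cite{Kirkup}, and covers the case in which every $k_j$ is $1$ and every variable occurs in every form. Theorem~\ref{thm:forms} has two further quick consequences.

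\begin{corollary}\label{cor:cube}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Suppose that $m$ affine hyperplanes cover $\{0,1\}^n$, that no $m-1$ of them do, and that every variable occurs in one of their equations. Then, $m\ge n/2+1$.
\item Suppose that all maximal permanents of a complex $m\times(2m-1)$ matrix vanish. Then, either some column is zero, or all maximal permanents of some $m-1$ rows vanish.
\end{enumerate}
\end{corollary}

Part~(i) matches a construction of Linial and Radhakrishnan~\cite{LR}. The best earlier lower bound we know is $n^{2/3-o(1)}$, due to Sauermann and Xu~\cite{SX}. Part~(ii) was conjectured in~\cite{Kirkup}.

We have not determined $w(r)$ exactly for every $r$. The example in Theorem~\ref{thm:lb}(i) needs a projective plane, and this leaves the following question, whose first unresolved case is $r=7$.

\begin{problem}
Let $r\ge3$. Does $w(r)=r^2-r+1$ imply that there is a projective plane of order $r-1$?
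\end{problem}

\section{Lower bounds}

Part~(i) of Theorem~\ref{thm:lb} is \cite[Theorem~1.1]{BDFH}, and we only recall the example. Its vertices are the incident point-line pairs of a projective plane of order $r-1$. Each point and each line gives an edge, consisting of the pairs in which it occurs. Any two points are collinear, so in a strong coloring the $r^2-r+1$ edges given by points have distinct weights.

For part~(ii), put $q=2r/\ell\ge2$ and take disjoint nonempty sets $B_{ij}$, indexed by the ordered pairs of distinct elements of $\mathbb{Z}_{q+1}$. If $\ell$ is even, let $|B_{ij}|=\ell/2$. If $\ell$ is odd, then $q$ is even, and we let $|B_{ij}|=(\ell+1)/2$ when $j-i\in\{1,\dots,q/2\}$ and $|B_{ij}|=(\ell-1)/2$ otherwise. The edges are the sets $g_{ij}=B_{ij}\cup B_{ji}$, of size $\ell$, and the sets $h_i=\bigcup_{j\ne i}B_{ij}$, of size $r$. The edges $g_{ij}$ and $h_i$ split each other. With only $q$ weights we have $\omega(h_i)=\omega(h_j)$ for some $i\ne j$, and then $g_{ij}$ is monochromatic.

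The other two theorems are also sharp, in the following sense. If the weights $1,2$ give $n$ distinct colors, then $\binom n2\le\sum_v c(v)\le 2r|E|$. So $p=\Omega(n^{2-r})$ is necessary for the distinct colors in Theorem~\ref{thm:two}. In Theorem~\ref{thm:forms} we cannot replace $2|I|-1$ by $2|I|-2$, as the product $x_1^m-x_2^m$ with $k_1=k_2=m-1$ shows.

\section{Tools used in the proofs}\label{sec:tools}

Here we collect the known results on which we rely. The first three are familiar in combinatorics (see~\cite{Alon} for the first and~\cite{JLR} for the third).

\begin{cn}
Suppose that $P\in\C[x_1,\dots,x_n]$ contains a monomial $x_1^{\beta_1}\cdots x_n^{\beta_n}$ of degree $\deg P$. If $\Lambda_j\subseteq\C$ and $|\Lambda_j|>\beta_j$ for all $j$, then $P$ is nonzero at some point of $\Lambda_1\times\dots\times\Lambda_n$.
\end{cn}

\begin{hall}
Let $s_1,\dots,s_m$ and $k_1,\dots,k_n$ be nonnegative integers with $\sum_{j\in N(I)}k_j\ge\sum_{i\in I}s_i$ for all $I\subseteq[m]$. Then, there are nonnegative integers $t_{ij}$, vanishing unless $j\in N(\{i\})$, such that $\sum_jt_{ij}=s_i$ for all $i$ and $\sum_it_{ij}\le k_j$ for all $j$.
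\end{hall}

\begin{chern}
If $Y$ is a binomial random variable and $0<\delta<1$, then $\Pr(Y\le(1-\delta)\E(Y))\le\exp(-\delta^2\E(Y)/2)$.
\end{chern}

The remaining tools come from complex geometry. All sheaves are taken in the analytic topology.

\begin{bries}[\cite{Brieskorn}; see also~\cite{OT}]
Let $U$ be the complement of finitely many affine hyperplanes $g_i=0$ in a complex vector space. Then, the $\C$-span of the $p$-fold wedge products of the forms $dg_i/g_i$ maps isomorphically onto the de Rham cohomology $H^p(U,\C)$.
\end{bries}

By resolution of singularities~\cite{Hironaka}, such a $U$ can be written as $X\setminus D$, where $X$ is a smooth projective variety and $D$ is a simple normal crossing divisor. Thus the components of $D$ are smooth, and in suitable local coordinates $z_1,z_2,\dots$ the divisor is $z_1\cdots z_h=0$. The sheaf $\Omega^p(\log D)$ of \emph{logarithmic $p$-forms} is locally free. A local basis consists of the $p$-fold wedge products of
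\begin{equation}\label{eq:basis}
\frac{dz_1}{z_1},\ \dots,\ \frac{dz_h}{z_h},\ dz_{h+1},\ dz_{h+2},\ \dots.
\end{equation}

\begin{del}[{\cite[Corollaire~3.2.13]{Deligne}}]
For $U=X\setminus D$ as above and every $k$,
\[
\dim H^k(U,\C)=\sum_{p+q=k}\dim H^q(X,\Omega^p(\log D)).
\]
\end{del}

\begin{hyp}[{see, e.g., \cite[Chapter~8]{Voisin}}]
Let $\K$ be a bounded complex of sheaves on $X$.
\begin{enumerate}[label=(H\arabic*)]
\item\label{h1} A closed global section of $\K^p$ has a class in $\HH^p(X,\K)$, and this class is compatible with maps of complexes and with restriction to open sets. If $H^q(X,\K^{p'})=0$ for all $q>0$ and all $p'$, then every element of $\HH^p(X,\K)$ is such a class.
\item\label{h2} A quasi-isomorphism (a map of complexes inducing isomorphisms on the cohomology of all stalks) induces isomorphisms on hypercohomology.
\item\label{h3} For the holomorphic de Rham complex of $U$ we have $\HH^p(U,\Omega_U^\bullet)=H^p(U,\C)$, and the class of a closed holomorphic form is its de Rham class.
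\end{enumerate}
\end{hyp}

We prove Theorem~\ref{thm:forms} in Section~\ref{sec:forms}. The later sections use only counting. They deduce the results on hypergraphs, beginning with the shortest argument, and then Corollary~\ref{cor:cube}.

\section{Products of linear forms contain monomials with small exponents}\label{sec:forms}

We first describe the idea. Coefficients of a polynomial are integrals over a torus. We show that the volume form of the torus is cohomologous to $(L_1\cdots L_m)^2/x^\alpha$ times a form with at most simple poles, for a suitable monomial $x^\alpha$. These poles cancel at most one copy of each $L_i$. Hence some multiple of $L_1\cdots L_m$ contains a monomial dividing $x^\alpha$.

Let $L_i=\sum_ja_{ij}x_j$, for $i\in[m]$, be nonzero linear forms. Adding an unused variable if necessary, we assume $n\ge2$. To describe functions and forms we put $x_n=1$, and we let
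\[
U=\{(x_1,\dots,x_{n-1})\in\C^{n-1}: x_1\cdots x_{n-1}L_1\cdots L_m\ne0\}.
\]
The \emph{basic forms} are the members of the indexed list
\[
\theta_j=\frac{dx_j}{x_j}\quad(1\le j<n),\qquad \lambda_i=\frac{dL_i}{L_i}\quad(1\le i\le m).
\]
(Some of them may coincide or be zero.) Let $A^p$ be the $\C$-span of their $p$-fold wedge products, and let $\Theta=\theta_1\wedge\dots\wedge\theta_{n-1}$. Fix $X$ and $D$ with $U=X\setminus D$ as in Section~\ref{sec:tools}.

The first two lemmas are known (see~\cite{ESV} and~\cite[\S2]{EV}, respectively). We include their short proofs.

\begin{lemma}\label{lem:esv}
For all $p$ we have $H^0(X,\Omega^p(\log D))=A^p$, and $H^q(X,\Omega^p(\log D))=0$ for $q>0$.
\end{lemma}

\begin{proof}
A rational function $g$ without zeros or poles on $U$ is, locally on $X$, a unit times a Laurent monomial in $z_1,\dots,z_h$. So $dg/g$ is logarithmic, and $A^k\subseteq H^0(X,\Omega^k(\log D))$. By the theorems of Brieskorn and Deligne,
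\[
\dim A^k=\dim H^k(U,\C)=\sum_{p+q=k}\dim H^q(X,\Omega^p(\log D)).
\]
The term with $q=0$ is already at least $\dim A^k$. Hence it equals $\dim A^k$, and the other terms vanish.
\end{proof}

For a vector $\nu=(\nu_Z)$ of integers indexed by the components $Z$ of $D$, put
\[
\K_\nu^p=\Omega^p(\log D)\Big(-\sum_Z\nu_ZZ\Big).
\]
Locally, the sections of this sheaf are the logarithmic forms multiplied by the monomial $z^\nu$ that has order $\nu_Z$ along each $Z$. Exterior differentiation makes $\K_\nu$ a complex, and its restriction to $U$ is $\Omega_U^\bullet$.

\begin{lemma}\label{lem:local}
Let $\nu'_Z=\min\{\nu_Z,1\}$ for all $Z$. Then, the inclusion $\K_\nu\subseteq\K_{\nu'}$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We pass from $\nu'$ to $\nu$ by raising one positive entry by $1$ at a time. So let $\kappa_Z\ge1$, and let $\kappa^+$ be obtained from $\kappa$ by raising this entry. It suffices to show that all stalks of $\K_\kappa/\K_{\kappa^+}$ are exact. Away from $Z$ they are zero.

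At a point of $Z$, choose the coordinates so that $Z$ is $z_1=0$. Then $\K_{\kappa^+}=z_1\K_\kappa$. The contraction $\iota$ with the vector field $z_1\,\partial/\partial z_1$ preserves both complexes. If $g$ is holomorphic and $\beta$ is a wedge product of forms from~\eqref{eq:basis}, then Cartan's formula gives
\[
(d\iota+\iota d)(gz^\kappa\beta)=\Big(\kappa_Zg+z_1\frac{\partial g}{\partial z_1}\Big)z^\kappa\beta .
\]
Thus $d\iota+\iota d$ acts on the quotient as multiplication by $\kappa_Z\ne0$, and the quotient is exact.
\end{proof}

For the next two lemmas, fix nonnegative integers $t_{ij}$ such that $t_{ij}=0$ whenever $a_{ij}=0$. Put $s_i=\sum_jt_{ij}$ and $\alpha_j=\sum_it_{ij}$, write $x^\alpha=x_1^{\alpha_1}\cdots x_n^{\alpha_n}$, and let
\[
F=\prod_{i,j}\Big(\frac{L_i}{x_j}\Big)^{t_{ij}}=\frac{L_1^{s_1}\cdots L_m^{s_m}}{x^\alpha}.
\]

\begin{lemma}\label{lem:key}
There is a form $\eta\in A^{n-1}$ such that $F\eta$ and $\Theta$ have the same class in $H^{n-1}(U,\C)$.
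\end{lemma}

\begin{proof}
Let $\nu_Z$ be the order of $F$ along $Z$, and define $\nu'$ as in Lemma~\ref{lem:local}. Since $F$ has no zeros or poles on $U$, multiplication by $F$ is an isomorphism of sheaves $\Omega^p(\log D)\to\K_\nu^p$. By Lemma~\ref{lem:esv} and~\ref{h1}, every element of $\HH^{n-1}(X,\K_\nu)$ is the class of a form $F\eta$ with $\eta\in A^{n-1}$. By Lemma~\ref{lem:local} and~\ref{h2}, the same is true of every element of $\HH^{n-1}(X,\K_{\nu'})$.

We claim that $\Theta$ is a global section of $\K_{\nu'}^{n-1}$. It is a global section of the line bundle $\Omega^{n-1}(\log D)$, so it suffices to show that this section vanishes along every $Z$ with $\nu_Z>0$. Fix such a $Z$. Since $F$ vanishes along $Z$, so does one of its factors $L_i/x_j$, and for this factor $a_{ij}\ne0$. For $1\le h\le n$ put
\[
\Theta_h=\frac{a_{ih}x_h}{L_i}\,\Theta .
\]
If $h<n$, then $\Theta_h$ is obtained from $\Theta$ by replacing $\theta_h$ with $\lambda_i$. Moreover, $\Theta_1+\dots+\Theta_n=\Theta$. Hence every $\Theta_h$, including $\Theta_n$, lies in $A^{n-1}$ and is a global section of $\Omega^{n-1}(\log D)$. The identity
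\[
\Theta=\frac1{a_{ij}}\cdot\frac{L_i}{x_j}\cdot\Theta_j
\]
now proves the claim.

The form $\Theta$ is closed, so it has a class in $\HH^{n-1}(X,\K_{\nu'})$. By the first paragraph this is also the class of some $F\eta$. Restricting to $U$ and using~\ref{h3} completes the proof.
\end{proof}

\begin{lemma}\label{lem:coef}
Suppose that $s_i\ge1$ for all $i$. Then, there is a set $I\subseteq\{2,\dots,m\}$ such that the polynomial
\[
Q=\prod_{i\in I}L_i^{s_i-1}\prod_{i\notin I}L_i^{s_i}\in\C[x_1,\dots,x_n]
\]
contains a monomial dividing $x^\alpha$.
\end{lemma}

\begin{proof}
Let $T$ be the torus given by $|x_j|=\rho^{\,n-j}$ for $1\le j<n$. If $\rho$ is large, then on $T$ the first nonzero term of each $L_i$ exceeds the sum of the others in absolute value, so $T\subseteq U$. For every Laurent polynomial $G$, the integral $\int_TG\Theta$ is $(2\pi\sqrt{-1})^{n-1}$ times the constant term of $G$. In particular, Lemma~\ref{lem:key} gives $\int_TF\eta=\int_T\Theta\ne0$. So there is a wedge product $\beta$ of $n-1$ basic forms, with distinct indices, such that
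\begin{equation}\label{eq:nonzero}
\int_TF\beta\ne0 .
\end{equation}

We may assume that $\lambda_1$ is not a factor of $\beta$. Indeed, suppose that $\beta=\lambda_1\wedge\zeta$. Since $d\zeta=0$, Stokes' theorem gives
\[
0=\int_Td(F\zeta)=\sum_{i=1}^ms_i\int_TF\lambda_i\wedge\zeta-\sum_{j=1}^{n-1}\alpha_j\int_TF\theta_j\wedge\zeta .
\]
The term with $i=1$ is nonzero. Hence another term is nonzero, and it gives a product without $\lambda_1$ that satisfies~\eqref{eq:nonzero}.

Let $I$ be the set of all $i$ such that $\lambda_i$ is a factor of $\beta$, and let $J$ be the set of all $j<n$ such that $\theta_j$ is \emph{not} a factor of $\beta$. Then $|I|=|J|$. The forms $dL_i$ have constant coefficients, so for some constant $\gamma$,
\[
\beta=\gamma\,\frac{\prod_{j\in J}x_j}{\prod_{i\in I}L_i}\,\Theta
\qquad\text{and}\qquad
F\beta=\gamma\,\frac{Q\prod_{j\in J}x_j}{x^\alpha}\,\Theta .
\]
The last fraction is a homogeneous Laurent polynomial of degree $0$ in $x_1,\dots,x_n$, so putting $x_n=1$ does not change its constant term. By~\eqref{eq:nonzero} this term is nonzero. That is, $Q$ contains the monomial $x^\alpha/\prod_{j\in J}x_j$.
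\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
By~\eqref{eq:hall} all the forms are nonzero. Let $P=L_1\cdots L_m$. We use induction on $m$.

First suppose that~\eqref{eq:hall} is strict for every nonempty proper subset of $[m]$. (This includes the case $m=1$.) Then Hall's theorem applies with $s_1=1$ and $s_2=\dots=s_m=2$, and gives integers $t_{ij}$ with $\alpha_j\le k_j$ for all $j$. The polynomial $Q$ of Lemma~\ref{lem:coef} is a multiple of $P$, because $1\notin I$. So every monomial contained in $Q$ is divisible by a monomial contained in $P$, and $P$ contains a monomial dividing $x^\alpha$.

Now suppose that equality holds in~\eqref{eq:hall} for a nonempty proper subset $I_0$. For $i\notin I_0$, obtain $L_i'$ from $L_i$ by setting $x_j=0$ for all $j\in N(I_0)$. If $I\subseteq[m]\setminus I_0$ is nonempty, then
\[
\sum_{j\in N(I)\setminus N(I_0)}k_j\ge\big(2|I\cup I_0|-1\big)-\big(2|I_0|-1\big)=2|I|.
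\]
By induction, both $P_0=\prod_{i\in I_0}L_i$ and $P_1=\prod_{i\notin I_0}L_i'$ contain monomials dividing $x_1^{k_1}\cdots x_n^{k_n}$. They have no variable in common, so $P_0P_1$ contains such a monomial too. Finally, $P_0P_1$ is the sum of the terms of $P$ that have degree exactly $|I_0|$ in the variables indexed by $N(I_0)$. So $P$ contains that monomial.
\end{proof}

We will apply Theorem~\ref{thm:forms} in the following form. The \emph{cost} of a nonzero linear form is $1$ if it involves only one variable, and $2$ otherwise. Let $\mu(I)$ be the total cost of the forms $L_i$ with $i\in I$.

\begin{corollary}\label{cor:avoid}
Let $L_1,\dots,L_m$ be nonzero linear forms and let $k$ be a positive integer with $k|N(I)|\ge\mu(I)$ for all $I\subseteq[m]$. Then, for all sets $\Lambda_1,\dots,\Lambda_n\subseteq\C$ of size $k+1$ and all $b_1,\dots,b_m\in\C$, there is a point $x\in\Lambda_1\times\dots\times\Lambda_n$ with $L_i(x)\ne b_i$ for every $i$.
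\end{corollary}

\begin{proof}
Let $m_j$ be the number of forms that involve only $x_j$. By hypothesis $k_j:=k-m_j\ge0$. Each of these forms forbids at most one element of $\Lambda_j$, and after deleting the forbidden elements at least $k_j+1$ remain.

Let $M$ index the forms of cost $2$. Given $I\subseteq M$, add to $I$ all forms of cost $1$ whose variable is indexed by $N(I)$. The hypothesis for the enlarged set gives $\sum_{j\in N(I)}k_j\ge2|I|$. By Theorem~\ref{thm:forms}, the polynomial $\prod_{i\in M}(L_i-b_i)$ contains a monomial of top degree dividing $x_1^{k_1}\cdots x_n^{k_n}$. Now apply the Combinatorial Nullstellensatz to the reduced sets.
\end{proof}

\section{Hypergraphs with well separated vertices are strongly 2-weighted}\label{sec:two}

In this and the next two sections there is one variable $x_e$ for each edge $e$, so $N(\cdot)$ is a set of edges. For distinct vertices $u$ and $v$, let
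\[
L_{uv}=\sum_{e\ni u}x_e-\sum_{e\ni v}x_e .
\]
The value of this form at $\omega$ is $c(u)-c(v)$, and $x_e$ occurs in it exactly when $e$ separates $u$ and $v$.

For part~(i) of Theorem~\ref{thm:two}, take one form $L_{uv}$ for each of the $\binom n2$ pairs, and let $S$ be any set of pairs. Each pair in $S$ is separated by at least $2r(n-r)$ edges, all in $N(S)$, while each edge separates exactly $r(n-r)$ pairs. Hence $|N(S)|\ge2|S|\ge\mu(S)$. Corollary~\ref{cor:avoid} with $k=1$ and all $b_i=0$ gives the required weights.

For part~(ii), the number of edges separating two given vertices is binomial with mean
\[
2\binom{n-2}{r-1}p\ge(2+2\varepsilon-o(1))rn .
\]
By Chernoff's bound it is less than $2rn$ with probability $e^{-\Omega(n)}$. A union bound over all pairs completes the proof.

\section{Every nice $r$-uniform hypergraph is strongly $(r^2-r+1)$-weighted}\label{sec:strong}

Let $H$ be as in Theorem~\ref{thm:strong}. Take one form $L_{uv}$ for each pair $\{u,v\}$ that lies in an edge. These forms are nonzero because $H$ is nice. By Corollary~\ref{cor:avoid} with $k=r(r-1)$, it suffices to prove that
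\begin{equation}\label{eq:goal}
\mu(S)\le r(r-1)|N(S)|
\end{equation}
for every set $S$ of such pairs. (The constants $b_i$ allow for prescribed numbers added to the colors.)

For $C\subseteq V$ define
\[
\sigma(C)=\sum_{e\text{ splits }C}|e\cap C| .
\]
Regard $S$ as a graph without isolated vertices. Let $C$ range over the vertex sets of its components, and let $S_C$ be the set of pairs of $S$ inside $C$. Since $S_C$ is connected, an edge that splits $C$ separates some pair in $S_C$, and so belongs to $N(S)$. The sets $C$ are disjoint, and therefore
\begin{equation}\label{eq:sigma}
\sum_C\sigma(C)\le\sum_{e\in N(S)}|e|\le r|N(S)| .
\end{equation}
Thus~\eqref{eq:goal} will follow once we show that $\mu(S_C)\le(r-1)\sigma(C)$ for each $C$.

First suppose that no edge contains $C$. Then every pair in $S_C$ lies in an edge that splits $C$, so
\[
\mu(S_C)\le2|S_C|\le\sum_{e\text{ splits }C}|e\cap C|\,(|e\cap C|-1)\le(r-1)\sigma(C).
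\]

Now suppose that some edge contains $C$, so that $t=|C|\le r$. For $v\in C$, let $d(v)$ be the number of edges that contain $v$ and split $C$. Then $\sigma(C)=\sum_{v\in C}d(v)$. Any two vertices of $C$ are separated by an edge, and this edge splits $C$. Hence at most one vertex has $d(v)=0$, and $\sigma(C)\ge t-1$. If $\sigma(C)\ge t$, then
\[
\mu(S_C)\le2\binom t2=t(t-1)\le(r-1)\sigma(C).
\]
If $\sigma(C)=t-1$, then one vertex $v_0$ has $d(v_0)=0$ and all others have $d(v)=1$. Each of the $t-1$ pairs $\{v_0,v\}\subseteq C$ is then separated by exactly one edge, so its form has cost~$1$. Consequently,
\[
\mu(S_C)\le2\binom{t-1}2+(t-1)=(t-1)^2\le(r-1)\sigma(C).
\]
This proves~\eqref{eq:goal} and Theorem~\ref{thm:strong}.

\section{Every $r$-uniform hypergraph without isolated edges is weakly 3-weighted}\label{sec:weak}

In a uniform hypergraph an edge is split by every other edge that meets it. So part~(i) of Theorem~\ref{thm:weak} is the case $\ell=r$ of part~(ii), which we now prove. Let $k=\lceil2r/\ell\rceil$, and give each edge a list of $k+1$ positive numbers.

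Call an edge $e$ \emph{relevant} if it contains no other edge and each of its vertices lies in an edge that splits $e$. We claim that only relevant edges need attention. Every edge contains an inclusion-minimal edge, so it is enough to consider a minimal edge $e$ that is not relevant. Some $u\in e$ lies in no edge splitting $e$, which means that every edge through $u$ contains all of $e$. Let $f$ be an edge that splits $e$, and let $v\in e\cap f$. Since the weights are positive, $c(v)\ge c(u)+\omega(f)>c(u)$. So $e$ is never monochromatic.

For each relevant edge $e$, fix a vertex $v_e\in e$ and let
\[
L_e=\sum_{v\in e\setminus\{v_e\}}L_{vv_e}.
\]
If $L_e$ is nonzero at $\omega$, then $e$ is not monochromatic. The coefficient of $x_f$ in $L_e$ is $|e\cap f|$ if $v_e\notin f$, and $|e\cap f|-|e|$ if $v_e\in f$. Thus $x_f$ occurs in $L_e$ exactly when $f$ splits $e$. In particular, $L_e\ne0$.

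Let $S$ be a set of relevant edges. Let $C$ range over the vertex sets of the components of the hypergraph formed by $S$, and let $S_C$ be the set of members of $S$ inside $C$. If an edge splits no member of $S_C$, then by connectivity it either contains $C$ or misses $C$. So every edge that splits $C$ belongs to $N(S)$, and~\eqref{eq:sigma} holds again.

Next we show that $\sigma(C)\ge\ell|S_C|$. If $S_C=\{e\}$, then $C=e$, and each vertex of $e$ lies in an edge that splits $e$. Hence $\sigma(C)\ge|e|\ge\ell$. If $|S_C|\ge2$, then no member of $S_C$ equals $C$, since it would contain another member. So each member splits $C$ and contributes at least $\ell$ to $\sigma(C)$.

Summing over $C$ gives $\ell|S|\le r|N(S)|$, and hence $k|N(S)|\ge2|S|\ge\mu(S)$. Corollary~\ref{cor:avoid} now yields weights from the lists for which no relevant edge is monochromatic.

\section{Covers of the cube and permanents}

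Here we prove Corollary~\ref{cor:cube}, using the maximum deficiency argument known from minimal unsatisfiable formulas~\cite{AL}. In part~(i), let the hyperplanes be $L_i=b_i$. In part~(ii), let the rows of the matrix be the coefficient vectors of $L_1,\dots,L_m$, and assume that any $m-1$ rows have a nonzero maximal permanent. In both cases it suffices to show that $|N([m])|\le2m-2$.

The product $P=L_1\cdots L_m$ contains no squarefree monomial. In~(i) this follows from the Combinatorial Nullstellensatz. In~(ii) it holds because the coefficients of these monomials are the maximal permanents. Choose $I_0\subseteq[m]$ maximizing $2|I_0|-|N(I_0)|$. By Theorem~\ref{thm:forms} with all $k_j=1$, the maximum is at least $2$. So we are done if $I_0=[m]$.

Suppose that $I_0\ne[m]$, and define $P_0$ and $P_1$ as in the proof of Theorem~\ref{thm:forms}. By maximality, $|N(I)\setminus N(I_0)|\ge2|I|$ for all $I\subseteq[m]\setminus I_0$. Hence $P_1$ contains a squarefree monomial.

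In~(i), the hyperplanes indexed by $I_0$ do not cover the cube, so we can give the variables indexed by $N(I_0)$ values in $\{0,1\}$ that avoid them. After this substitution, the part of top degree of $\prod_{i\notin I_0}(L_i-b_i)$ is $P_1$. The Combinatorial Nullstellensatz then extends the chosen values to an uncovered point, a contradiction.

In~(ii), $P_0$ divides a product of $m-1$ of the forms, and that product contains a squarefree monomial. So $P_0$ contains one as well. Hence so do $P_0P_1$ and $P$, again a contradiction.

\begin{thebibliography}{99}

\bibitem{ADR}
L.~Addario-Berry, K.~Dalal, and B.~A. Reed, \emph{Degree constrained subgraphs}, Discrete Appl. Math. \textbf{156} (2008), 1168--1174.

\bibitem{AL}
R.~Aharoni and N.~Linial, \emph{Minimal non-two-colorable hypergraphs and minimal unsatisfiable formulas}, J. Combin. Theory Ser.~A \textbf{43} (1986), 196--204.

\bibitem{Alon}
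N.~Alon, \emph{Combinatorial Nullstellensatz}, Combin. Probab. Comput. \textbf{8} (1999), 7--29.

\bibitem{BGN}
T.~Bartnicki, J.~Grytczuk, and S.~Niwczyk, \emph{Weight choosability of graphs}, J. Graph Theory \textbf{60} (2009), 242--256.

\bibitem{BDFH}
P.~Bennett, A.~Dudek, A.~Frieze, and L.~Helenius, \emph{Weak and strong versions of the 1-2-3 conjecture for uniform hypergraphs}, E-print: arXiv:1511.04569, 2015.

\bibitem{Brieskorn}
E.~Brieskorn, \emph{Sur les groupes de tresses (d'apr\`es V.~I. Arnol'd)}, S\'eminaire Bourbaki 1971/72, Lecture Notes in Math., vol.~317, Springer, 1973, pp.~21--44.

\bibitem{Cao}
L.~Cao, \emph{Total weight choosability of graphs: towards the 1-2-3-conjecture}, J. Combin. Theory Ser.~B \textbf{149} (2021), 109--146.

\bibitem{Deligne}
P.~Deligne, \emph{Th\'eorie de Hodge. II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{40} (1971), 5--57.

\bibitem{Deng}
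K.~Deng, \emph{Regular graphs are universally 3-edge-weightable}, E-print: arXiv:2602.06659, 2026.

\bibitem{ESV}
H.~Esnault, V.~Schechtman, and E.~Viehweg, \emph{Cohomology of local systems on the complement of hyperplanes}, Invent. Math. \textbf{109} (1992), 557--561; erratum, \textbf{112} (1993), 447.

\bibitem{EV}
H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar, vol.~20, Birkh\"auser, 1992.

\bibitem{Hironaka}
H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem{JLR}
S.~Janson, T.~{\L}uczak, and A.~Ruci\'nski, \emph{Random graphs}, Wiley-Interscience, 2000.

\bibitem{KKP}
M.~Kalkowski, M.~Karo\'nski, and F.~Pfender, \emph{The 1-2-3-conjecture for hypergraphs}, J. Graph Theory \textbf{85} (2017), 706--715.

\bibitem{KLT}
M.~Karo\'nski, T.~{\L}uczak, and A.~Thomason, \emph{Edge weights and vertex colours}, J. Combin. Theory Ser.~B \textbf{91} (2004), 151--157.

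\bibitem{Keusch}
R.~Keusch, \emph{A solution to the 1-2-3 conjecture}, J. Combin. Theory Ser.~B \textbf{166} (2024), 183--202.

\bibitem{Kirkup}
G.~A. Kirkup, \emph{Minimal primes over permanental ideals}, Trans. Amer. Math. Soc. \textbf{360} (2008), 3751--3770.

\bibitem{LR}
N.~Linial and J.~Radhakrishnan, \emph{Essential covers of the cube by hyperplanes}, J. Combin. Theory Ser.~A \textbf{109} (2005), 331--338.

\bibitem{OT}
P.~Orlik and H.~Terao, \emph{Arrangements of hyperplanes}, Grundlehren Math. Wiss., vol.~300, Springer, 1992.

\bibitem{SX}
L.~Sauermann and Z.~Xu, \emph{Essential covers of the hypercube require many hyperplanes}, Combin. Probab. Comput. \textbf{34} (2025).

\bibitem{Voisin}
C.~Voisin, \emph{Hodge theory and complex algebraic geometry. I}, Cambridge University Press, 2002.

\bibitem{WZ}
T.-L. Wong and X.~Zhu, \emph{Total weight choosability of graphs}, J. Graph Theory \textbf{66} (2011), 198--212.

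\bibitem{Zhu}
X.~Zhu, \emph{Every nice graph is $(1,5)$-choosable}, J. Combin. Theory Ser.~B \textbf{157} (2022), 524--551.

\end{thebibliography}

\end{document}
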